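\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\title[A Reid--Tai obstruction for Ricci limits]{A Reid--Tai obstruction for Ricci limits and K\"ahler-Einstein currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset O(N)$ be any non-trivial finite group. We show that if $\R^N/\Gamma$ is a non-collapsed limit of smooth manifolds with Ricci curvature bounded below, then some $\gamma\neq 1$ in $\Gamma$ satisfies $N-\tr\gamma\leq C\log(N|\Gamma|)$, for a universal constant $C$. The singularity need not be isolated, and the obstruction applies to groups whose order is exponential in $N$. As a consequence, the singular K\"ahler-Einstein metrics on symmetric powers of high dimensional manifolds, and on most cyclic quotients of $(\mathbb{P}^1)^n$, are non-collapsed RCD spaces but not non-collapsed Ricci limits.
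\end{abstract}

\maketitle

\section{Introduction}
The singular K\"ahler-Einstein metrics constructed by Eyssidieux-Guedj-Zeriahi~\cite{EGZ} share many properties with limits of smooth manifolds with Ricci curvature bounded below. When a K\"ahler approximation with such a bound is available, Guedj-Guenancia-Zeriahi~\cite{GGZ} showed that they are K\"ahler currents. Chen-Chiu-Hallgren-Sz\'ekelyhidi-T\^o-Tong~\cite{CCHSTT} proved this in general, using approximations whose Ricci curvature is only controlled in $L^1$, and they deduced the RCD property from suitable $L^p$ control. Following this and the works \cite{Sz,FGS}, Guo-Song-Sturm~\cite{GSS} showed that singular K\"ahler-Einstein metrics on compact klt spaces always define non-collapsed RCD spaces.

It is natural to ask whether the detour through integral bounds is needed. Could one keep a pointwise lower bound for the Ricci curvature by giving up the complex structure, and allowing approximating manifolds of any topology? By a \emph{non-collapsed Ricci limit} of dimension $N$ we mean a pointed Gromov-Hausdorff limit of complete Riemannian $N$-manifolds without boundary, with uniform lower bounds for the Ricci curvature and for the volume of the unit ball at the base point. Our main result restricts all quotient singularities of such limits.

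\begin{theorem}\label{thm:main}
There is a universal constant $C_0$ with the following property. Let $\Gamma\subset O(N)$ be a non-trivial finite group, and suppose that $\R^N/\Gamma$ is a non-collapsed Ricci limit, for instance a tangent cone of one. Then there is an element $\gamma\neq1$ of $\Gamma$ with
\[ N-\tr\gamma\leq C_0\log(N|\Gamma|). \]
\end{theorem}

We make no assumption on the fixed sets of $\Gamma$, on an upper bound for the Ricci curvature, or on the existence of a spin structure. By passing to tangent cones, the same conclusion holds for each non-trivial isotropy subgroup. For example, a stratum of an orbifold limit with isotropy of order two has codimension $O(\log N)$.

The theorem is a Riemannian counterpart of two algebraic facts. Quotient singularities in codimension at least three are rigid (Schlessinger~\cite{Sch}), and by the Reid--Tai criterion~\cite{Reid} a crepant resolution requires an element $\gamma\in U(n)$ whose rotation angles $\theta_i\in[0,2\pi)$ add up to $2\pi$. For such an element $N-\tr\gamma=2\sum(1-\cos\theta_i)\leq4\pi$. For K\"ahler-Einstein metrics we obtain the following.

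\begin{theorem}\label{thm:KE}
There are $c>0$ and $n_0$ such that the following hold for $n\geq n_0$.
\begin{enumerate}
\item Let $Z$ be a compact K\"ahler-Einstein manifold of dimension $n$, with Einstein constant of any sign, and let $2\leq d\leq e^{cn}$. Then the singular K\"ahler-Einstein space $\mathrm{Sym}^dZ$ is not a non-collapsed Ricci limit.
\item Let $r\leq e^{cn}$ be a prime. For all but a proportion $e^{-cn}$ of the weights $(a_1,\ldots,a_n)\in(\mathbb{F}_r^\times)^n$, the K\"ahler-Einstein Fano variety $(\mathbb{P}^1)^n/\mu_r$ is not a non-collapsed Ricci limit, and $\mathbb{C}^n/\mu_r$ is not an asymptotic cone of any complete $2n$-manifold with $\Ric\geq0$.
\end{enumerate}
\end{theorem}

The familiar obstructions to being a non-collapsed Ricci limit are topological (see Kapovitch-Mondino~\cite{KM}). In particular Simon-Topping~\cite{ST} and Bru\`e-Pigati-Semola~\cite{BPS} ruled out $\R^{N-3}\times C(\mathbb{RP}^2)$. The spaces above are orientable and have resolutions, and our obstruction instead uses the flat metric on the cone. If the metric on the link may be changed, then there are many positive results, such as those of Zhou~\cite{Zhou} and Reiser~\cite{Rei}. For obstructions to desingularizing by Einstein metrics see Ozuch~\cite{Oz}, LeBrun-Ozuch~\cite{LO} and Yao~\cite{Yao}. Our constant $C_0$ is large, so we obtain nothing in low dimensions, and we do not know whether the logarithm can be removed.

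Let us outline the proof. A manifold close to $\R^N/\Gamma$ carries a $\Gamma$-cover outside a thin set, which we call the core. We first use Colding's formula~\cite{Col12} for the Green's function of this cover to build coordinates whose failure to be flat decays at a high rate. The estimates are propagated inwards with the function $|\nabla u|^2-4u$, which goes back to Weinberger~\cite{We} (see Biquard-Hein~\cite{BH} for a related use of the equation $\Delta u=2N$). The main step is then to show that the core can always be made smaller. The heat kernel based at \emph{any} point, even inside the core, concentrates where the cover is almost flat. It has a centre in $\R^N/\Gamma$, and the lifts of these centres extend the cover. The condition on traces ensures that Brownian motion avoids the remaining core.

Section~\ref{sec:back} contains background. In Section~\ref{sec:neck} we construct the cover, and in Section~\ref{sec:coord} the coordinates. Section~\ref{sec:core} is the main step, and the theorems are proved in Section~\ref{sec:end}.

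\section{Background}\label{sec:back}
We argue by contradiction, assuming that $N-\tr\gamma>C_0\log(N|\Gamma|)$ for all $\gamma\neq1$. This passes to subgroups, and tangent cones of non-collapsed Ricci limits are again such limits. We can therefore replace $\Gamma$ by a non-trivial isotropy subgroup whose fixed space has maximal dimension. Then $\R^N=\R^k\times\R^m$, where $\Gamma$ acts trivially on $\R^k$ and freely on $\R^m\setminus\{0\}$. We write $\cC=\R^N/\Gamma$, call $\R^k$ its \emph{axis}, and set
\[ Q=N|\Gamma|,\qquad L=\log Q,\qquad A_\gamma=(1-\gamma)^T(1-\gamma),\qquad \ell(y)=\min_{\gamma\neq1}|y-\gamma y|. \]
The function $\ell$ is invariant and $2$-Lipschitz. For $\gamma\neq1$ and $y=(\xi,\zeta)\in\R^k\times\R^m$ we have
\begin{equation}\label{eq:trace}
0\leq A_\gamma\leq4,\qquad 4m\geq\tr A_\gamma\geq2C_0L,\qquad \ell(y)\geq4|\zeta|/|\Gamma|.
\end{equation}
In particular $m$ and $Q$ are as large as we like once $C_0$ is large.

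Since $\cC$ is a cone, there are complete manifolds $(M_j,o_j)\to(\cC,0)$ with $\Ric\geq-\delta_j$ and $\delta_j\to0$. We choose $R_j\to\infty$ so slowly that $\delta_jR_j^2\to0$, and that $B(o_j,2R_j)$ is $o(1)$-close to the ball in $\cC$ and has comparable volume. We drop the index $j$ and pass to subsequences freely, and $o(1)$ refers to $j\to\infty$. In Sections~\ref{sec:neck} and~\ref{sec:coord} constants may depend on $N$ and $\Gamma$.

From \cite{CC96,CC97,Col97} we use volume convergence, the volume cone theorem, the segment inequality, cutoff functions with $|\nabla\chi|^2+|\Delta\chi|\leq Cr^{-2}$ at scale $r$, and the fact that almost Euclidean balls contain topological balls of comparable size. The heat kernel has Gaussian bounds, and the Dirichlet Green's function of $B(o,R_j)$ is at most $Cd^{2-N}$ (see \cite{LY}).

A \emph{cover} will mean a principal $\Gamma$-bundle with the lifted metric. Suppose that a cover is trivial over the balls of radius $s$ centred in some region. Then it can be pulled back under any map $\Phi$ into that region whose local oscillation is below $s/10$. Indeed, take a fine open covering $U_\alpha\ni x_\alpha$, and identify the fibers over nearby points $\Phi(x_\alpha)$ along minimizing geodesics. The cocycle condition holds by the local triviality.

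We also need estimates with explicit dependence on $N$. Let $B_t$ be Brownian motion with generator $\Delta$, and let $\nu_{x,t}=H(x,\cdot,t)\,d\mathrm{vol}$ be its law when $B_0=x$. The following hold with universal constants $C$ as long as $\delta_jt$ is small.
\begin{itemize}
\item[(a)] The measure $\nu=\nu_{x,t}$ satisfies the logarithmic Sobolev inequality
\[ \int f^2\log f^2\,d\nu\leq\lambda\int|\nabla f|^2d\nu\quad\text{whenever }\int f^2d\nu=1, \]
with $\lambda=5t$. For any probability measure this inequality implies that a function $h$ with $|\nabla h|\leq1$ differs from its mean by more than $s$ with probability at most $2e^{-s^2/\lambda}$. See \cite[Chapter 5]{BGL}.
\item[(b)] Brownian motions from $x,x'$ can be coupled so that $d(B_t,B_t')\leq e^{\delta_jt}d(x,x')$ for all $t$. See \cite{RS}.
\item[(c)] By Laplacian comparison, $\sup_{s\leq t}d(x,B_s)$ exceeds $C\sqrt{Nt}+r$ with probability at most $Ce^{-r^2/Ct}$.
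\item[(d)] A harmonic function $h$ on $B(x,\sqrt t)$ satisfies $|\nabla h|(x)\leq CNt^{-1/2}\sup|h|$, by the Cheng-Yau estimate.
\end{itemize}
The next lemma is a consequence of Ni's version~\cite{Ni} of Perelman's entropy formula.

\begin{lemma}\label{lem:ni}
Fix $\theta\in(0,1)$. For large $j$, all $x\in B(o,3)$ and $t\leq1/2$, at least half of the times $T\in[t,(1+\theta)t]$ satisfy
\[ T\int|\nabla\log H|^2d\nu_{x,T}\leq N,\qquad T^2\int\Big|\nabla^2\log H+\frac g{2T}\Big|^2d\nu_{x,T}\leq C\theta^{-2}L, \]
where $C$ is universal.
\end{lemma}
\begin{proof}
Let $I(t)=\int|\nabla\log H|^2d\nu_{x,t}$. Bochner's formula gives $I'\leq-2\int|\nabla^2\log H|^2d\nu+2\delta_jI$, and $\int\Delta\log H\,d\nu=-I$. Hence $J=\frac N{2t}-I$ satisfies $J\geq-N\delta_j$, and
\[ t^2\int\Big|\nabla^2\log H+\frac g{2t}\Big|^2d\nu\leq\frac12(t^2J)'+\delta_jt^2I. \]
Now $J$ is the derivative of $S(t)=\frac N2\log(4\pi et)+\int\log H\,d\nu$. We have $S(0^+)=0$, while $S(1)\leq\log|\Gamma|+o(1)$ by convergence to the heat kernel of $\cC$. So $\int_0^1|J|\leq\log|\Gamma|+o(1)$. The result follows by integrating the last display against a cutoff function on $[t,(1+\theta)t]$.
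\end{proof}

\section{Covers of neck regions}\label{sec:neck}
We first follow the axis down to the scale at which $M$ stops looking like $\cC$. Fix a small $\epsilon=\epsilon(N,\Gamma)$, and write $\Psi$ for quantities that tend to zero with $\epsilon$.

\begin{proposition}\label{prop:neck}
There are $\rho=\rho_j\to0$, sets $X,K\subset M$ with $K$ closed, a point $p\in X\cap B(o,2)$, and a cover $\pi$ of $B(o,R_j)\setminus K$, with the following properties.
\begin{enumerate}
\item $K$ lies within $o(1)$ of the axis, and the cover converges to $\R^N\setminus\R^k$.
\item In $B(p,\rho^{2/3})$ the set $K$ lies within $10\rho$ of $X$. For $x\in X\cap B(p,\rho^{2/3})$ and $\rho\leq s\leq r\leq\rho^{2/3}$, the pair $(B(x,r),X)$ is $\Psi r$-close to a ball of $\cC$ together with its axis, and $X\cap B(x,r)$ is covered by $C(r/s)^{k+1}$ balls of radius $s$.
\item $K\cap B(p,2)$ is covered by balls $B(z_\alpha,s_\alpha)$, where neighboring balls have comparable radii and $s_\alpha=20\rho$ near $p$. If $q\in B(p,\rho^{3/4})$ and $d(q,X)\geq10^3\rho$, then uniformly in $q$
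\[ \sum_\alpha\big(s_\alpha/d(q,z_\alpha)\big)^{N-4}\leq o(1)+C\big(\rho/d(q,X)\big)^{m-5}. \]
\item No subsequence of $(M,\rho^{-1}d,p)$ converges to $\cC$, with any base point.
\end{enumerate}
\end{proposition}
\begin{proof}
Call $x$ \emph{conical} at scale $r$ if $B(x,r/\epsilon)$ is $\epsilon r$-close, as a pointed space, to a ball centred on the axis. Let $r_0\to0$ so slowly that $B(o,2R_j)$ is $o(r_0)$-close to the ball in $\cC$, and put $r_i=2^{-i}r_0$ and $D_i=B(o,1+\sqrt{r_i})$. Let $X_0$ be the set of points of $B(o,2R_j)$ that are conical at scale $r_0$, and $K_0$ its closed $r_0$-neighborhood. We pull back the standard cover to $B(o,R_j)\setminus K_0$.

Suppose that we have $X_i$, and a cover outside a set $K_i$, where $K_i\cap D_{i+1}$ lies within $r_i$ of $X_i$. We say that step $i$ succeeds if each $x\in X_i\cap D_{i+1}$ has a \emph{chart}, meaning an $\epsilon^2r_i$-approximation of $B(x,r_i/\epsilon^2)$ by some ball in $\cC$. In this case let $X_{i+1}$ be the set of points of $D_{i+1}$ within $r_i$ of $X_i$ that are conical at scale $r_{i+1}$. In the inner half of a chart, the points of the axis are conical at the scales $r_i$ and $r_{i+1}$, and all conical points are within $\Psi r_i$ of the axis. By induction $X_i$ and $X_{i+1}$ are therefore $\Psi r_i$-close to the axis in the Hausdorff sense, away from $\partial D_{i+1}$.

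To extend the cover, consider
\[ U=\{x\in D_{i+2}: d(x,X_i)<2r_i,\ d(x,X_{i+1})>r_{i+1}\}. \]
Move each point of $U$ radially to distance $3r_i$ from the axis. This is independent of the chart up to $\Psi r_i$, and the image lies in an almost Euclidean region, so we can pull the cover back to $U$. Where $d(x,X_i)>3r_i/2$, transport along the radial segments identifies the result with the old cover. We delete the closure of $\{x\in D_{i+2}:d(x,X_i)\leq3r_i/2\}$ from the old domain and glue in $U$. This defines $K_{i+1}$.

Since $M$ is smooth, there is a first step $i$ that fails, at some point $p$. Set $\rho=r_i$, $X=X_i$ and $K=K_i$. Then (1), (4) and the first assertions of (2) hold by construction. The part of $X_l$ in a ball of radius $r\geq r_l$ is covered by $C\Psi^{-k}$ balls of radius $\Psi r$, and iterating gives the covering bound for every $X_l$. Finally $K$ is contained in the $2r_l$-neighborhoods of the $X_l$, where for $l\leq i-3$ we only need the part outside $D_{l+2}$. This part is at distance at least $c\sqrt{r_l}$ from $p$, and so contributes at most $Cr_l^{(m-5)/2}$ to the sum in (3). The last three levels contribute $C(\rho/d(q,X))^{m-5}$, by summing over dyadic annuli around $q$.
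\end{proof}

The rest of the proof is devoted to contradicting (4). Let $q$ be as in (3), with a lift $\tilde q$. Let $G\sim d(\tilde q,\cdot)^{2-N}$ be the Dirichlet Green's function of the component of the cover containing $\tilde q$, and put $b=G^{1/(2-N)}$.

\begin{lemma}\label{lem:green}
After increasing $\delta_j\to0$, we have for all such $q$ and all $r\leq\rho^{3/4}$
\[ \int_{\pi^{-1}(B(q,r)\cap\{d(\cdot,X)\geq10^3\rho\})}\big|1-|\nabla b|^2\big|\,G\leq Cer^2,\qquad e=\delta_j+\big(\rho/d(q,X)\big)^{m-5}. \]
\end{lemma}
\begin{proof}
Let $\psi=(1-|\nabla b|^2)G$ and $d_q=d(\pi(\cdot),q)$. By \cite{Col12}, away from $\tilde q$ we have
\[ -\Delta\psi=\tfrac12b^{-N}\Big(\big|\nabla^2b^2-\tfrac1N(\Delta b^2)g\big|^2+\Ric(\nabla b^2,\nabla b^2)\Big)\geq-2\delta_j|\nabla b|^2G. \]
At the pole $\psi=o(d^{2-N})$, so $\Delta\psi$ has no atom there. Summing over $\Gamma$ shows that $G\leq Cd_q^{2-N}$, and then the gradient estimate gives
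\begin{equation}\label{eq:apriori}
|\nabla b|^2G\leq C\min\{d_q,d(\pi(\cdot),K)\}^{-2}d_q^{4-N}.
\end{equation}
Choose $\chi=\chi_1\chi_2$, where $\chi_1$ cuts off each $B(z_\alpha,2s_\alpha)$ within $B(z_\alpha,4s_\alpha)$, and $\chi_2$ is supported in $B(p,1)$ and equals $1$ on $B(p,1/2)$. We claim that the measure
\[ \lambda=|\psi|\Big(1_{\operatorname{supp}\nabla\chi_2}+\sum_\alpha s_\alpha^{-2}1_{B(z_\alpha,4s_\alpha)}\Big)d\mathrm{vol}\quad\text{on }\operatorname{supp}\chi \]
has mass at most $Ce$. For the sum this follows from \eqref{eq:apriori} and property (3).

For the first term consider any sequence of poles. If $e$ does not tend to zero we only need a uniform bound. This follows from the identity $\Delta b^{4-N}=2(4-N)|\nabla b|^2G$, tested with cutoff functions. The same identity shows that $\int\chi|\nabla b|^2G\leq C$, and that $\psi$ has little mass near the axis in $\operatorname{supp}\nabla\chi_2$. In general the limit of $G$ is harmonic on $\R^N\setminus\R^k$, and is bounded by $C|x|^{2-N}$ if we place the origin at the limit of $p$. So it equals $c|x|^{2-N}$. The flux identity $\int G\Delta\chi=-(N-2)|S^{N-1}|$ and property (3) give $|1-c|\leq C\limsup e$. The gradients converge in $L^2$ off the axis, and therefore the first term has mass at most $o(1)+Ce$. Since the sequence of poles was arbitrary, we can absorb $o(1)$ in $\delta_j$. This proves the claim.

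Testing the inequality for $\Delta\psi$ with $\chi$ now gives $\int\chi|\Delta\psi|\leq Ce$. Let $x$ be in the domain of integration, and let $G_x$ be the Green's function with pole $x$. Testing with $\chi G_x$, and using the gradient estimate for $G_x$, we get
\[ |\psi(x)|\leq C\int G_x\chi|\Delta\psi|+C\int G_x\,d\lambda. \]
The lemma follows, since the integral of $G_x(z)$ over $x\in\pi^{-1}B(q,r)$ is at most $Cr^2$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $x\in X\cap B(p,\rho^{4/5})$, and let $r\leq\rho^{4/5}$ with $r/\rho\to\infty$. Then $(M,r^{-1}d,x)$ subconverges to $\cC$ and $X$ to its axis. The covers converge to $\R^N\setminus\R^k$, with deck group conjugate to $\Gamma$ in $O(N)$, and each function $b$ with pole off the axis converges to the distance from its pole.
\end{proposition}
\begin{proof}
Rescale so that $r=1$, and let $(Y,\Sigma)$ be a limit of $(M,X)$. Then $\dim\Sigma\leq k+1$. By property (2) the covers are trivial on balls of definite size away from $X$, so they converge to a cover of $Y\setminus\Sigma$.

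Let $q$ converge to a point of $Y\setminus\Sigma$, and let $d$ be the distance from $\tilde q$. For small $s$ the set $\{b\leq s\}$ is connected and lies over $B(q,Cs)$, so $d\leq Cs$ on it. Let $I(s)$ be the mean of $d$ on $\{b=s\}$ for the probability measure $|\nabla b|\,dA/(|S^{N-1}|s^{N-1})$. The divergence theorem and Lemma~\ref{lem:green} give
\[ I(s)-I(s_0)\leq\frac1{|S^{N-1}|}\int_{s_0<b<s}b^{1-N}|\nabla b|=s-s_0+o(1). \]
Letting $s_0\to0$ we get $I(s)\leq s+o(1)$, and hence $\int_{b<s}(s-d)\geq\int_{\R^N}(s-|x|)_+-o(1)$. Bishop's inequality gives $\int(s-d)_+\leq\int_{\R^N}(s-|x|)_++o(1)$. So the small balls about $\tilde q$ have almost maximal volume, and $b-d\to0$ there. In particular $Y\setminus\Sigma$ is flat.

Let $\tilde Y$ be a component of the limit cover, with stabilizer $\Gamma_1$. Each limit $b^2$ is real analytic, and so has Hessian $2g$ on all of $\tilde Y$. Differences of these functions give a local isometry $y:\tilde Y\to\R^N$, and $b=|y-y(\tilde q)|$ for every pole $\tilde q$. Since $b>0$ away from $\tilde q$, the map $y$ is injective. Thus $\Gamma_1$ acts on $\R^N$ by isometries.

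Removing $\Sigma$ does not change distances in $Y$, by \cite[Theorem 3.9]{CC00}. So $y$ induces a $1$-Lipschitz map $Y\to\R^N/\Gamma_1$. Almost every segment from a point of $y(\tilde Y)$ misses the image of $\Sigma$, and hence lifts to $\tilde Y$. The map is therefore an isometry. There are finitely many cones $\R^N/\Gamma_1$ with $|\Gamma_1|\leq|\Gamma|$, so for small $\epsilon$ property (2) forces $Y=\cC$, with $\Sigma$ the axis and $\Gamma_1=\Gamma$.
\end{proof}

\section{Almost flat coordinates}\label{sec:coord}
Choose $\Lambda=\Lambda_j\to\infty$ so slowly that $\delta_j\Lambda^m\to0$ and $\Lambda\rho^{1/5}\to0$. \emph{From now on we rescale so that $\rho=1$.} We identify the deck group with $\Gamma\subset O(N)$ using Proposition~\ref{prop:flat} at scale $\Lambda$, and write $T_R=\{d(\cdot,X)\leq R\}$. Hitting probabilities refer to Brownian motion stopped on leaving $B(p,4\Lambda)$.

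The covering bound and the Gaussian bound give $\Prob_x(B_t\in T_{2R})\leq C(R^2/t)^{(m-1)/2}$ for $R\geq1$, with an extra factor $e^{-d(x,X)^2/Ct}$ if $d(x,X)\geq4R$. A visit to $T_R$ is followed by an expected time $cR^2$ in $T_{2R}$, and so
\begin{equation}\label{eq:hit}
\Prob_x(B\text{ visits }T_R\text{ after time }t)\leq C\Big(\frac{R^2}{t+d(x,X)^2}\Big)^{(m-3)/2}.
\end{equation}

We will modify the cover near $X$. Call a cover of $B(p,4\Lambda)\setminus K$ \emph{admissible}, with \emph{core} $K$, if for some $R$ independent of $j$ we have $K\subset T_R$, and the cover agrees with the original one outside $T_R$. We write $E^r$ for the closed $r$-neighborhood of a set $E$.

\begin{proposition}\label{prop:coord}
There are functions $u$ and $\xi=(\xi_1,\ldots,\xi_k)$ on $B(p,4\Lambda)$ with $\Delta u=2N$, $\Delta\xi=0$ and $\xi(p)=0$, such that every admissible cover carries an equivariant harmonic map $\zeta$ to $\R^m$ with the following properties. Write $y=(\xi,\zeta)$, and let $\Theta$ be the matrix $\langle\nabla y_i,\nabla y_l\rangle$.
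\begin{enumerate}
\item $|u|\leq C\Lambda^2$ and $|y|\leq C\Lambda$. Moreover $\zeta(B_t)$, set equal to zero once $B$ has hit $K$, is a martingale.
\item Over $B(p,3\Lambda)\setminus T_{\sqrt\Lambda}$ the quantities
\[ \Theta-I,\qquad\langle\nabla u,\nabla y\rangle-2y,\qquad|\nabla u|^2-4u,\qquad u-|y|^2 \]
have mean absolute value $O(\Lambda^{-200})$.
\end{enumerate}
\end{proposition}
\begin{proof}
In this proof we scale the metric by $\Lambda^{-2}$, keeping the names of the sets $T_R$. Take an orthonormal basis $e_i$ of $\R^N$ disjoint from $\R^k$, and an invariant family of poles converging to the points $q_\alpha=\pm10\gamma e_i$. Let $\Omega$ be the original cover over $B(p,5)\setminus T_{R_0}$, for a large fixed $R_0$. By the proof of \eqref{eq:hit}, Brownian motion from any point of $\Omega$ has a definite chance of reaching a fixed compact set off the axis before it hits $K$. So $c\leq b_\alpha\leq C$ and $|\nabla b_\alpha|\leq C\Lambda$ on $\Omega$, and Lemma~\ref{lem:green} gives $\int_\Omega(1-|\nabla b_\alpha|^2)^2\leq C\Lambda^{7-m}$.

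Solve $\Delta w_\alpha=2N$ with $w_\alpha-b_\alpha^2\in H^1_0(\Omega)$. Since $\Delta b^2=2N|\nabla b|^2$, we have $|w_\alpha|\leq C$ and $\|w_\alpha-b^2_\alpha\|_{H^1}\leq C\Lambda^{(7-m)/2}$. It follows that $|\nabla w_\alpha|^2-4w_\alpha$ has $L^1$ norm $O(\Lambda^{5-m/2})$. We have
\begin{equation}\label{eq:bochner}
\Delta(|\nabla w|^2-4w)=2|\nabla^2w-2g|^2+2\Ric(\nabla w,\nabla w)\qquad\text{if }\Delta w=2N.
\end{equation}
Testing with a cutoff function shows that $\nabla^2w_\alpha-2g$ has $L^2$ norm $O(\Lambda^{-m/5})$ over $B(p,4)\setminus T_{2R_0}$.

Let $\bar u$ be the average of the $w_\alpha$, and $\bar y=-(400|\Gamma|)^{-1}\sum q_\alpha w_\alpha$. Then $\bar u$ is invariant, while $\bar y$ is equivariant and harmonic, and converges to the identity of $\R^N$. The first three quantities in (2), formed with $\bar u,\bar y$, have gradients of $L^1$ norm $O(\Lambda^{2-m/5})$. They are therefore this close to invariant constants over $B(p,3)\setminus T_{\sqrt\Lambda}$. Here the Poincar\'e inequality holds with a uniform constant, by chaining balls along curves that move radially away from $X$ to a fixed connected region. We remove the constants by an equivariant linear change of $\bar y$, a translation along $\R^k$, and adding a constant to $\bar u$. Where $|\Theta-I|\leq1/2$, the vectors $\nabla\bar y_i$ form a basis of the tangent space. Expanding $\nabla\bar u$ in this basis bounds the fourth quantity by the other three.

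Finally solve for $u$ and $\xi$ on $B(p,4)$, and for $\zeta$ on the admissible cover, with the boundary values of $\bar u,\bar y$ outside a fixed tube $T_R$, and with zero boundary values on the rest of the boundary and on $K$. By \eqref{eq:hit} this changes the functions and their gradients by $O(\Lambda^{2-m/2})$ over $B(p,3)\setminus T_{\sqrt\Lambda}$. To arrange $\xi(p)=0$, replace $(u,\xi)$ by $(u-2\langle a,\xi\rangle+|a|^2,\xi-a)$ with $a=\xi(p)$. Since $m$ is large, (2) follows on scaling back.
\end{proof}

We next carry these estimates inwards. The function
\[ v=u-|\xi|^2 \]
plays the role of the squared distance from the axis, and it is defined on the core as well.

\begin{lemma}\label{lem:transfer}
After adding a constant $O(\Lambda^{-100})$ to $u$, on $B(p,2\Lambda)$ the map $\xi$ is $(1+o(1))$-Lipschitz, and
\[ |\nabla v|^2\leq4v,\qquad\Delta v\geq2m-1. \]
Moreover, take an admissible cover, and let $\tau$ be the hitting time of a closed set between $K^r$ and $T_R$, for fixed $r,R>0$. For $x\in B(p,\Lambda)$ outside this set we have, up to errors $o(1)$,
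\begin{align}
\|\Theta(x)\|&\leq1+\E_x\big[|\nabla y|^2\big],\label{eq:E1}\\
(v-|\zeta|^2)(x)&\leq\E_x\big[v+2\tau|\nabla y|^2\big],\label{eq:E2}\\
(|\zeta|^2-v)(x)&\leq\E_x\big[v+|\zeta|^2+2d(x,\cdot)^2+2|\zeta(x)|^2|\nabla y|^2\big].\label{eq:E3}
\end{align}
Here the functions on the right are evaluated at $B_\tau$, and the expectations are over $\{\tau<\infty\}$.
\end{lemma}
\begin{proof}
For $a\in\R^N$ with $|a|\leq C\Lambda$ put
\[ u_a=u-2\langle a,y\rangle+|a|^2,\qquad P_a=|\nabla u_a|^2-4u_a. \]
By \eqref{eq:bochner} and Bochner's formula, $P_a$ and $\langle\Theta e,e\rangle$, for unit vectors $e$, are subharmonic up to negligible Ricci terms. We apply optional stopping at the minimum of $\tau$ and $\Lambda^{2-1/N}$. By the latter time $B$ has moved less than $\Lambda/10$, except with exponentially small probability, and its density is at most $C\Lambda^{1/2-N}$. Hence by Proposition~\ref{prop:coord} and \eqref{eq:hit}, the terminal values of $P_a$, $\Theta-I$ and $u-|y|^2$ contribute $O(\Lambda^{-100})$.

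If $a,e\in\R^k$, then the functions are defined on $M$ and we need not stop at $\tau$. This bounds $\nabla\xi$, and hence $\Delta v$. Taking $a=\xi(x)$ gives $|\nabla v|^2\leq4v+O(\Lambda^{-100})$ at $x$. For general $e$ we obtain \eqref{eq:E1}, with error $O(\Lambda^{-100})$ on $B(p,2\Lambda)$. Inserting this in $\Delta(u-|y|^2)=2(N-\tr\Theta)$ and using the Markov property gives \eqref{eq:E2}.

Finally take $a=y(x)$. Then $P_a(x)\geq4(|\zeta|^2-v)(x)$. With $a'=(\xi(x),0)$ we have $|\nabla u_{a'}|^2\leq4u_{a'}$, and so everywhere on the cover
\[ P_a\leq4u_{a'}+4|\zeta|^2+8|\zeta(x)|^2|\nabla y|^2,\qquad u_{a'}\leq v+2d(x,\cdot)^2. \]
This gives \eqref{eq:E3}.
\end{proof}

For $1\leq l\leq m/5$ the function $\phi=(v+s)^{-l}$ satisfies $\Delta\phi\leq-lm\,\phi^{1+1/l}$. Jensen's inequality gives $\E_x\phi(B_t)\leq(v(x)+s+mt)^{-l}$. So, until $B$ leaves $B(p,2\Lambda)$,
\begin{equation}\label{eq:vhit}
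\Prob_x\big(v(B)\leq s\text{ at some time}\geq t\big)\leq\Big(\frac{2s}{v(x)+mt}\Big)^l.
\end{equation}
Unlike \eqref{eq:hit}, this involves no dimensional constant. To use it we must know that $v$ is bounded on the core.

\begin{lemma}\label{lem:bound}
Let $\omega=(1+\Lambda^{-1/2}d(p,\cdot))^8$. For each admissible cover there is a constant $C$, independent of $j$, such that $|\zeta|+\sqrt v\leq C(1+d(\cdot,X))\,\omega$ on $B(p,\Lambda/4)$.
\end{lemma}
\begin{proof}
Let $R\geq1$ be as in the definition of admissibility, and let $Y$ be the supremum of $(|\zeta|+\sqrt v)/\omega$ on $T_{3R}\cap B(p,2\Lambda)$. Outside $B(p,\Lambda/2)$ this ratio is at most $1$. Apply Lemma~\ref{lem:transfer} to the hitting time of $T_{2R}$, at points whose distance from $X$ is comparable to a large fixed $R'$. By \eqref{eq:hit}, the right hand sides of \eqref{eq:E1} and \eqref{eq:E2} are at most $C(1+R'^{-20}Y^2)\omega^2$.

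By Proposition~\ref{prop:flat}, the lifts of such a point are joined by paths of length $CR'$ in the same region. The values of $\zeta$ at these lifts add up to zero, and so
\[ |\zeta|+\sqrt v\leq CR'(1+R'^{-10}Y)\,\omega\qquad\text{on }\partial T_{R'}. \]
The same bound holds in $T_{R'}\cap B(p,\Lambda/2)$, because $\sqrt v$ is $1$-Lipschitz and $\zeta(B)$ is a martingale. For large $R'$ this gives $Y\leq CR'+Y/2$. Now \eqref{eq:E1} gives $|\nabla y|\leq C\omega$ outside $T_{2R}$, and the lemma follows.
\end{proof}

\section{Shrinking the core}\label{sec:core}
\emph{In this section $C$ and $c_0$ denote positive universal constants.} We fix a large universal constant $A$, take $C_0$ much larger than $A^2$, and set
\[ \eta=Q^{-A},\qquad D=A\sqrt L. \]
An estimate holds \emph{locally} if for every $R$ it holds on $B(p,R)$ for all large $j$. All the estimates below are meant in this sense. This causes no difficulty with expectations: by \eqref{eq:hit} and Lemma~\ref{lem:bound}, paths that hit the core outside $B(p,R)$ contribute an amount that tends to zero as $R\to\infty$, uniformly for large $j$.

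\begin{definition}
We say that $\mathcal{P}(t)$ holds if there is an admissible cover whose core $K$ satisfies, locally,
\[ v\leq Q^{10}t\ \text{ on }K,\qquad\Prob_x\big(B\text{ visits }K^{D\sqrt t}\text{ at a time}\geq t\big)\leq\eta\ \text{ for every }x. \]
\end{definition}
Note that $x$ is allowed to lie in $K$. The original cover shows that $\mathcal{P}(t)$ holds for large $t$. Indeed $v\leq2D^2t$ on $K^{D\sqrt t}$ by Lemma~\ref{lem:bound}, so \eqref{eq:vhit} bounds the probability by $(4D^2/m)^{m/5}+o(1)$, which is less than $\eta$ by \eqref{eq:trace}.

\begin{proposition}\label{prop:step}
$\mathcal{P}(t)$ implies $\mathcal{P}((1-Q^{-2})t)$.
\end{proposition}

The proof takes up the rest of this section. We rescale the metric and the functions $u,y$ so that $t=1$. Let $h_r(x)$ be the probability of hitting $K^r$ from $x$, and set
\[ \cG=\{h_D<\eta^{1/2}\},\qquad\cG_0=\{h_D<\eta^{2/3}\}. \]
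Since $h_D(B)$ is a supermartingale and $\E_xh_D(B_1)\leq\eta$, after time $1$ the path stays in $\cG$ with probability at least $1-\eta^{1/2}$, and in $\cG_0$ with probability at least $1-\eta^{1/3}$. By the coupling (b), we have $h_1\leq2\eta^{1/2}$ on $\cG^{D-2}$.

\begin{lemma}\label{lem:good}
At points where $h_1\leq2\eta^{1/2}$ we have
\begin{equation}\label{eq:good}
\|\Theta\|-1,\ \big|u-|y|^2\big|\ \leq\ Q^{300}h_1^{1/2}+o(1)\ \leq\ \eta^{1/5}.
\end{equation}
Moreover the following hold for every starting point $x$, with $t_*=\eta^{-1/20}$ and $\theta=10^{-4}$.
\begin{enumerate}
\item There is a Brownian motion $W$ in $\R^N$, independent of $B_1$, such that with probability at least $0.99$ a lift of the path satisfies $|y(B_s)-y(B_1)-W_{s-1}|\leq1$ for $1\leq s\leq t_*$.
\item We have $\displaystyle\int_{1+\theta/10}^{1+\theta}\int_{\cG^1}\big(|\nabla^2y|^2+|\Theta-I|\big)\,d\nu_{x,s}\,ds\leq\eta^{1/20}$.
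\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau$ be the hitting time of $K^1$, and note that $v\leq Q^{11}$ on $K^2$. Decomposing $\tau$ dyadically, and using \eqref{eq:vhit} with $l=30$, (c) and the Cauchy-Schwarz inequality, we get
\begin{equation}\label{eq:weight}
\E_x\big[1+\tau+d(x,B_\tau)^2;\,\tau<\infty\big]\leq Q^{20}h_1(x)^{1/2}+o(1).
\end{equation}
Let $Y$ be the infimum of the numbers that locally bound $|\zeta|$ on $K^2$. It is finite by Lemma~\ref{lem:bound}, and (d) gives $|\nabla y|\leq Q^3(Y+1)$ on $\partial K^1$. Suppose that $Y\geq Q^{100}$. On $\{v=Y\}$ we then have $h_1\leq Y^{-26}$ by \eqref{eq:vhit}, so \eqref{eq:E3} and \eqref{eq:weight} give $|\zeta|^2\leq2Y+2$ there. Stopping the martingale $\zeta(B)$ on this level set gives $Y^2\leq2Y+2$, which is absurd. Hence $Y<Q^{100}$, and \eqref{eq:good} follows from Lemma~\ref{lem:transfer} and \eqref{eq:weight}. In \eqref{eq:E3} we first absorb the term $|\zeta(x)|^2$, and then use $v(x)\leq2Q^{11}+2d(x,B_\tau)^2$. We also obtain $|\nabla y|^2\leq Q^{300}$ outside $K^1$.

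Let $\sigma$ be the first time $\geq1$ at which $B\notin\cG$. It\^o's formula for $u-|y|^2$ gives $\E\int_1^{\sigma\wedge t_*}(N-\tr\Theta)\leq\eta^{1/5}$. Together with the upper bound for $\Theta$ this implies
\begin{equation}\label{eq:gram}
\E\int_1^{\sigma\wedge t_*}|\Theta-I|(B_s)\,ds\leq\eta^{1/10}.
\end{equation}
Up to time $\sigma$ we can write $dy(B)=\Theta^{1/2}dW$, so (1) follows from Doob's inequality.

For (2) apply It\^o's formula to $\chi(s)(\tr\Theta-N)$, where $\chi$ is supported in $(1,2)$ and equals $1$ on $[1+\theta/10,1+\theta]$. Since $\Delta\tr\Theta\geq2|\nabla^2y|^2-o(1)$, \eqref{eq:gram} shows that the times before $\sigma$ contribute at most $C\eta^{1/10}$. Starting from any point of $\cG^1$, the expected integral of $|\nabla^2y|^2$ up to time $\tau\wedge1$ is at most $Q^{300}$, and $\tau<\infty$ has probability less than $1/2$. By the Markov property the times after $\sigma$ therefore contribute at most $CQ^{300}\eta^{1/2}$.
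\end{proof}

The map $y$ is multivalued on $M$, so (a) does not apply to it directly. The next lemma replaces the heat kernel by a measure on the cover for which it does apply.

\begin{lemma}\label{lem:local}
Let $\nu=\nu_{x,T}$ with $1\leq T\leq2$, and let $V\geq0$ be continuous on $\cG^1$ with $\int_{\cG^1}Vd\nu\leq CL$. Write $\nu$ also for the measure with the same density on the cover. Then there is a probability measure $\mu=f^2\nu$ on the cover, where $f\in H^1$ has compact support over $\cG^1$, such that:
\begin{enumerate}
\item $\int|\nabla f|^2d\nu+\int Vd\mu\leq CL$.
\item $\mu$ satisfies the logarithmic Sobolev inequality with $\lambda=20$.
\item If $\mu(E)\geq1/2$, then the $C\sqrt L$-neighborhood of $\pi(E)$ has $\nu$-measure at least $0.9$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega$ be the cover over the intersection of $\{d(\cdot,\cG)<1\}$ with a large ball. We maximize
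\[ \mathcal{J}(f)=\int\big(f^2\log f^2-20|\nabla f|^2-Vf^2\big)\,d\nu \]
over $f\in H^1_0(\Omega)$ with $\int f^2d\nu=1$. The function $F=(\sum_\gamma f^2\circ\gamma)^{1/2}$ descends to $M$, and by (a)
\[ \int_\Omega f^2\log f^2\,d\nu\leq\int_MF^2\log F^2\,d\nu\leq10\int_\Omega|\nabla f|^2d\nu. \]
So a maximizer exists, by the Rellich theorem (compare Rothaus~\cite{Ro}). An invariant test function, obtained by normalizing a cutoff of $(1-d(\cdot,\cG))_+$, shows that the maximum is at least $-\log|\Gamma|-CL$. This gives (1), as well as $\int F^2\log F^2d\nu\leq CL$. The entropy inequality then yields $\nu(\pi(E))\geq e^{-CL}$, and (3) follows from (a) applied to the distance from $\pi(E)$.

Finally let $\int\phi^2d\mu=1$, with $\phi$ bounded and Lipschitz. Testing the Euler-Lagrange equation with $f\phi^2$ gives
\[ 0\geq\mathcal{J}(f\phi)-\mathcal{J}(f)=\int\big(\phi^2\log\phi^2-20|\nabla\phi|^2\big)\,d\mu, \]
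which is (2).
\end{proof}

The constants here do not depend on $A$. We can therefore assume that the neighborhood in (3) lies in $\cG^{D/2}$, where \eqref{eq:good} holds. We now show that the heat kernel spreads out at least as in flat space, up to a constant, even if it starts in the core.

\begin{lemma}\label{lem:spread}
For every $x$ and $s\in[1,t_*]$, with probability at least $3/4$ we have $B_s\in\cG_0$ and $\ell(y(B_s))\geq\frac16\sqrt{sC_0L}$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:ni} and~\ref{lem:good}, there is a $T\in[1,1+\theta]$ for which Lemma~\ref{lem:local} applies to
\[ V=\Big|\nabla^2\log H+\frac g{2T}\Big|^2+\frac1N|\nabla\log H|^2+Q^{10}\big(|\nabla^2y|^2+|\Theta-I|\big). \]
Fix $\gamma\neq1$, and choose coordinates in which $A_\gamma$ is diagonal, with entries $a_i\in[0,4]$. Put $w_i=\langle\nabla\log H,\nabla y_i\rangle$, so that $Hw_i=\operatorname{div}(H\nabla y_i)$. Integration by parts gives
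\begin{align*}
\int w_i^2\,d\mu&=-\int\Big(\nabla^2\log H(\nabla y_i,\nabla y_i)+\nabla^2y_i(\nabla y_i,\nabla\log H)\Big)d\mu-2\int fw_i\langle\nabla f,\nabla y_i\rangle\,d\nu,\\
\int|\nabla y_i|^2d\mu&=-\int y_iw_i\,d\mu-2\int fy_i\langle\nabla f,\nabla y_i\rangle\,d\nu.
\end{align*}
Multiply by $a_i$ and sum, and let $Z=\sum a_i\int w_i^2d\mu$. We have $\|\Theta\|\leq2$ and $\sum a_i^2\leq4\tr A_\gamma$. So the first identity and Lemma~\ref{lem:local}(1) give
\[ Z\leq\tr A_\gamma+C\sqrt{L\tr A_\gamma}+1+C\sqrt{LZ}. \]
By \eqref{eq:trace} this implies $Z\leq2\tr A_\gamma$. The second identity gives
\[ 0.9\tr A_\gamma\leq\Big(\int|y-\gamma y|^2d\mu\Big)^{1/2}\big(\sqrt Z+C\sqrt L\big), \]
and therefore $\int|y-\gamma y|^2d\mu\geq\frac15\tr A_\gamma$.

The function $|y-\gamma y|$ has gradient at most $3$. By Lemma~\ref{lem:local}(2) and \eqref{eq:trace}, with $\mu$-probability at least $1/2$ it exceeds $\frac13\sqrt{\tr A_\gamma}$ for all $\gamma\neq1$ simultaneously. This condition is invariant under $\Gamma$. By Lemma~\ref{lem:local}(3) the same holds at $B_T$, with $\frac14$ in place of $\frac13$, with probability at least $0.9$.

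We now use Lemma~\ref{lem:good}(1) twice. Note that $\E|W_s-\gamma W_s|^2=2s\tr A_\gamma$, and that by Gaussian concentration the fluctuations of all the norms below are simultaneously at most $C\sqrt{sL}$, with probability $0.99$. Going back from $T$ to $1$, the inequalities hold at $B_1$ with the constant $\frac15$, with probability at least $0.85$. Given this, the mean square of $|(1-\gamma)(y(B_1)+W_{s-1})|$ is at least $\frac s{25}\tr A_\gamma$, and the lemma follows.
\end{proof}

It remains to extend the cover. Let $\kappa=C\sqrt L$ for a large $C$ independent of $A$, so that $D\geq10\kappa$. For $c\in\R^N$ and a set $\cF$ of at most $Q^2$ unit vectors, let $S(c,\cF)$ be the set of points of $\cG^{D/2}$ that have a lift at which
\[ |\langle y-c,e\rangle|\leq\kappa\quad\text{for all }e\in\cF. \]
We call $c$ a \emph{centre} of $x$ if $\inf_\cF\nu_{x,1}(S(c,\cF))>3/4$. The set of centres is invariant under $\Gamma$, and a centre of $x$ is also a centre of all sufficiently close points.

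\begin{lemma}\label{lem:centre}
Every point has a centre, and if $x\in\cG_0$ then $y(\tilde x)$ is a centre for each lift $\tilde x$. If $d(x,x')\leq\kappa$, and $c,c'$ are centres of $x,x'$, then $|c-\gamma c'|\leq4\kappa$ for some $\gamma$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:local} with $T=1$ and $V=0$, and let $c=\int y\,d\mu$. For any $\cF$, by (2) we have $|\langle y-c,e\rangle|\leq C\sqrt L$ for all $e\in\cF$ with $\mu$-probability at least $1/2$. So $c$ is a centre by (3). If $x\in\cG_0$, then $B$ stays in $\cG$ with probability at least $1-\eta^{1/6}$, and the second assertion follows from the exponential inequality for the martingales $\langle y(B),e\rangle$.

For the last assertion let $\cF$ consist of the $\Gamma$-orbits of the directions of all non-zero vectors $c-\gamma c'$. The coupling (b) gives points of $S(c,\cF)$ and $S(c',\cF)$ at distance at most $1.1\kappa$. Lift a geodesic between them, starting at the distinguished lift of the first. It ends at $\gamma$ times the distinguished lift of the second, for some $\gamma$. Pairing with the direction of $c-\gamma c'$, and using \eqref{eq:good}, we get $|c-\gamma c'|\leq4\kappa$.
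\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Choose $R'_j\to\infty$ so slowly that the preceding estimates hold on $B(p,R_j')$. Let $U$ be the open set of points in this ball that have a centre $c$ with $\ell(c)>20\kappa$. All the centres of such a point lie within $4\kappa$ of $\Gamma c$. So they fall into $|\Gamma|$ classes under the relation $|c_1-c_2|\leq8\kappa$, and $\Gamma$ permutes the classes simply transitively. The classes form a cover of $U$: each centre defines a local section, and any two such sections differ by a constant element of $\Gamma$. Over $U\cap\cG_0$, sending $\tilde x$ to the class of $y(\tilde x)$ identifies the old cover with the new one.

We obtain a cover of $U\cup\cG_0$, which is admissible by \eqref{eq:hit}. Let $K'$ be its core. Locally, a point $x\in K'$ has a centre $c$ with $\ell(c)\leq20\kappa$, so the $\R^m$-component of $c$ is at most $5|\Gamma|\kappa$ by \eqref{eq:trace}. Take $\cF$ to be an orthonormal basis. By (c) and \eqref{eq:good} there is a point within $C\sqrt N$ of $x$ at which $\sqrt v\leq CQ\kappa$. Hence $v(x)\leq Q^5$, which is the first requirement.

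By chaining Lemma~\ref{lem:centre} along a geodesic, each $z\in\cG_0$ satisfies $\ell(y(z))\leq C\kappa+Cd(z,K')$. So by Lemma~\ref{lem:spread}, for $s\in[1,t_*]$ and any starting point, the median of $d(B_s,K')$ is at least $c_0\sqrt{sC_0L}$. Since $C_0\gg A^2$, it follows from (a) that
\[ \Prob_x\big(d(B_s,K')\leq2D\big)\leq Q^{-3A}. \]
We use this at the times $s=1,1+Q^{-2},1+2Q^{-2},\ldots$ up to $t_*$. By (c), the probability that $B$ moves by more than $D$ in time $Q^{-2}$ is at most $e^{-Q}$. Thus the probability of visiting $(K')^D$ during $[1-Q^{-2},t_*-1]$ is at most $Q^2t_*(Q^{-3A}+e^{-Q})\leq\eta/3$. By \eqref{eq:vhit}, the probability of a later visit is at most $(Q^{11}/t_*)^{30}+o(1)\leq\eta/3$. This is the second requirement.
\end{proof}

\section{Proofs of the main results}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to the scale $\rho=1$. By Proposition~\ref{prop:step}, $\mathcal{P}(t)$ holds for a sequence of times tending to zero. Fix $s>0$. On $\{v\geq s\}$ the hitting probability in \eqref{eq:good} tends to zero with $t$, by \eqref{eq:vhit}. Along a diagonal sequence we therefore have $u-|y|^2\to0$ and $\|\Theta\|\leq1+o(1)$, uniformly on bounded subsets of $\{v\geq s\}$, for every $s$.

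Since $\Delta(u-|y|^2)=2(N-\tr\Theta)$, it follows that $\Theta\to I$ in $L^1$ and $\nabla(u-|y|^2)\to0$ in $L^2$ on such sets. So $|\nabla u|^2-4u\to0$ in $L^1$ there. This function is locally bounded by Lemmas~\ref{lem:transfer} and~\ref{lem:bound}. The volume of $\{v<s\}\cap B(p,R)$ tends to zero with $s$ uniformly in $j$, by \eqref{eq:vhit} and the lower bound for the heat kernel. Hence $|\nabla u|^2-4u\to0$ in $L^1$ on every ball $B(p,R)$, and by \eqref{eq:bochner} we get $\nabla^2u-2g\to0$ in $L^2$.

Let $Y$ be a limit of $(M,p)$ at this scale. By the segment inequality, any two points of $Y$ are joined by a minimizing geodesic along which the limit of $u$ satisfies $u''=2$. So $u$ has a minimum point $z$. Since $\Delta u=2N$, the Harnack inequality gives $u-u(z)\leq Cd(z,\cdot)^2$, and therefore $u=u(z)+d(z,\cdot)^2$. The equation $\Delta u=2N$ now says that the volume ratios at $z$ are constant, so $Y$ is a metric cone. It then coincides with its tangent cone at infinity, which is $\cC$ by Proposition~\ref{prop:flat}. This contradicts Proposition~\ref{prop:neck}(4).
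\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KE}]
In both cases the group acts freely in codimension one, so the product metric descends to a singular K\"ahler-Einstein metric on the klt quotient. At a general point of a diagonal, the tangent cone of $\mathrm{Sym}^dZ$ is $\R^{2nd}/\langle\gamma\rangle$, where $\gamma$ is an involution with $N-\tr\gamma=4n$. This exceeds $C_0\log(4nd)$ if $c$ is small and $n$ is large, which proves (1).

For (2), the element $\gamma_l=\mathrm{diag}(e^{2\pi ila_1/r},\ldots,e^{2\pi ila_n/r})$ has $N-\tr\gamma_l=2n-2\sum_i\cos(2\pi la_i/r)$. For $l\neq0$ and random weights, the cosines are independent and have non-positive mean. By Hoeffding's inequality, $N-\tr\gamma_l\geq n$ for all $l\neq0$, except with probability at most $re^{-n/8}$. If $c$ is small and $n$ is large, then this probability is at most $e^{-cn}$, and $n>C_0\log(2nr)$. By Theorem~\ref{thm:main} the cone $\mathbb{C}^n/\mu_r$ is then not a non-collapsed Ricci limit, and both assertions follow.
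\end{proof}

\end{document}
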